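\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\rbar}{\bar{\rho}}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Cor}{Cor}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\title{Lifting semisimple Galois representations to the Witt vectors}
\author{Claude}
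\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a global field and $k$ a finite field of characteristic $p$. We show that every semisimple representation $\rbar:\Gamma_F\to GL_n(k)$ with $n<p$ lifts to $GL_n(W(k))$. This proves a conjecture of Luo in this range, with no hypothesis on the image of $\rbar$, on its local behaviour, or on the roots of unity in $F$. After a finite extension of $k$, the same holds for irreducible representations of dimension prime to $p$ and less than $(p-1)(p-2)$. The lifts may ramify at infinitely many primes. We also show that semisimple representations lift modulo $p^2$ for all $n$ and $p$.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a mod $p$ representation of the absolute Galois group $\Gamma_F$ of a global field is whether it lifts to the Witt vectors. Ramakrishna \cite{R} showed that in dimension two, under hypotheses on the image, the obstructions can be removed by allowing ramification at auxiliary primes. The method was extended by Khare, Larsen and Ramakrishna \cite{KLR}, and to reductive groups by Fakhruddin, Khare and Patrikis \cite{FKP1}, \cite{FKP2}.

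Recently Luo \cite{Lu} proved that every $\rbar:\Gamma_F\to GL_n(k)$ has a finitely ramified lift to the integers of some finite, in general ramified, extension of $W(k)[1/p]$. The extension cannot always be avoided: Scavia \cite[Theorem 1.3]{Sc} found, for each odd $p$, a non-semisimple representation of $\Gamma_\Q$ with no lift modulo $p^2$. Luo conjectures that every \emph{semisimple} $\rbar$ lifts to $GL_n(W(k))$ \cite[Remark 1.2(3)]{Lu}. He announces forthcoming work on this, which we have not seen.

\subsection{Our results}
We prove the conjecture in all dimensions less than $p$.

\begin{thmalph}[see \S\ref{sec:small}]\label{thm:A}
Let $F$ be a global field and $\rbar:\Gamma_F\to GL_n(k)$ a semisimple representation. If the irreducible constituents of $\rbar\otimes\bar k$ have dimension less than $p$, then $\rbar$ lifts to $GL_n(W(k))$.
\end{thmalph}

If the residue field may be enlarged, the coefficient ring still being unramified, the range becomes quadratic in $p$.

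\begin{thmalph}[see \S\ref{sec:large}]\label{thm:B}
Let $p\geq 5$ and let $\rbar:\Gamma_F\to GL_n(k)$ be semisimple. If the irreducible constituents of $\rbar\otimes\bar k$ have dimension prime to $p$ and less than $(p-1)(p-2)$, then $\rbar\otimes k'$ lifts to $GL_n(W(k'))$ for some finite extension $k'/k$.
\end{thmalph}

Modulo $p^2$ no restriction is needed, so there is no semisimple analogue of Scavia's example. The proof is short, but we have not found the statement in the literature.

\begin{thmalph}[see \S\ref{sec:p2}]\label{thm:C}
For all $p$ and $n$, every semisimple $\rbar:\Gamma_F\to GL_n(k)$ lifts to $GL_n(W(k)/p^2)$.
\end{thmalph}

Theorems \ref{thm:A} and \ref{thm:B} come from Theorem \ref{thm:main}, which has no upper bound on $n$. It says that under a group-theoretic condition on the image, any finite collection of local lifts with Teichm\"uller determinant comes from a global lift.

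The general Galois-cohomological results known before, such as \cite[Theorem B]{FKP1}, require $p$ to be sufficiently large in terms of $n$ and $\rbar|_{\Gamma_{F(\mu_p)}}$ to be absolutely irreducible. They also use, as does \cite{FKP2}, hypotheses that keep the adjoint module apart from its Tate dual, and so exclude every $F$ containing $\mu_p$. We need none of these hypotheses. On the other hand, we do not prove Luo's conjecture in all dimensions, and our lifts to characteristic zero, like those of \cite{KLR} and \cite[Theorem B]{FKP1}, may ramify at infinitely many primes.

The proof has two parts. The first, Proposition \ref{prop:detect}, determines the dual cohomology classes that no auxiliary prime can detect. The second, Proposition \ref{prop:double}, is a form of the doubling method that applies to every finite $\F_p[\Gamma_F]$-module, for $p$ odd. It shows that a linear and a quadratic reciprocity law are the only obstructions.

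The device of compensating for the uncontrolled value of a class at its own prime by its values at other primes comes from \cite{KLR}. Matrices of such values at three primes are prescribed in \cite[\S 2]{FKR}, by a limiting argument which we adapt. Working with corestrictions of Kummer classes follows the proofs of the theorems of Neukirch and Shafarevich in \cite[Chapter IX]{NSW}. A related procedure for moving ramification is \cite[Lemma 5.2]{Lu}.

\subsection{Motivation}
Let us explain the origin of the hypotheses. For $p$ odd the group $1+pM_n(W(k))$ is torsion free. So at a prime $q\nmid p$ where $\rbar$ is unramified, inertia acts unipotently in any lift to $W(k)$. An auxiliary prime therefore tests a dual class only against \emph{nilpotent} matrices commuting with Frobenius. If Frobenius is a unipotent element $u$, the test misses one scalar for each size of Jordan block. These scalars are invariant under conjugation, and are multiplied by $i$ when $u$ is replaced by $u^i$. They must therefore vanish when $u$ is conjugate to $u^i$ for some $i\not\equiv1 \bmod p$. A simple group in which this fails has no nontrivial projective representation of dimension less than $(p-1)(p-2)$.

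\smallskip

In \S\ref{sec:main} we prove Theorem \ref{thm:main}. In \S\ref{sec:app} we combine it with finite group theory and with the existence of local lifts.

\subsection{Notation}
Representations and cochains are continuous, and $k$ is a finite field of characteristic $p$. We write $W=W(k)$ and $W_m=W/p^m$. If $F$ has characteristic $p$, then $\Gamma_F$ has $p$-cohomological dimension at most one and every $\rbar$ lifts to $W$. We therefore assume that $\operatorname{char}F\neq p$.

For a place $v$ we let $\Gamma_v$ be a decomposition group. For a prime $q\nmid p$, with residue field of order $|q|$, we let $\sigma_q$ be a lift of Frobenius and $\tau_q$ a generator of tame inertia. The $p$-adic cyclotomic character is $\kappa$ and its reduction is $\omega$. We fix a generator $\zeta$ of $\mu_p$, use it to identify $\mu_p$ with $\F_p(\omega)$, and regard $\inv_v$ on $H^2(\Gamma_v,\mu_p)$ as $\F_p$-valued. For an $\F_p[\Gamma_F]$-module $A$ we put $A^*=\Hom(A,\mu_p)$. We use local and global duality as in \cite[Chapters VII, VIII]{NSW}.

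\section{Global lifts with prescribed local components}\label{sec:main}

In this section $p$ is odd, $p\nmid n$, and $\rbar:\Gamma_F\to GL_n(k)$ is absolutely irreducible. Put $\g=\mathfrak{sl}_n(k)$, with the adjoint action, so that $M_n(k)=\g\oplus k$. The pairing $\langle X,Y\rangle=\mathrm{Tr}_{k/\F_p}\tr(XY)$ identifies $\g^*$ with $\g\otimes\omega$. We put $\z=H^0(\Gamma_F,\g^*)$; this may be nonzero.

A matrix over $W$ or $W_m$ is \emph{normalized} if its determinant is a Teichm\"uller representative, and a lift is normalized if all its values are. Since $p\nmid n$, any lift can be normalized by a twist.

Let $K_m$ be the kernel of $SL_n(W_m)\to SL_n(k)$. We have $(1+p^rY)^p\equiv1+p^{r+1}Y \bmod p^{r+2}$ for $r\geq1$. Hence for $m\geq2$ the Frattini quotient of $K_m$ is $K_2=\g$.

\subsection{Main theorem}

\begin{ass}\label{ass}
The group $\rbar(\Gamma_F)$ has a normal subgroup $M$ such that:
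\begin{enumerate}
\item $M$ is perfect, of order divisible by $p$;
\item either $n=2$, or each element $u\in M$ of $p$-power order is conjugate in $M$ to $u^i$ for some $i\not\equiv1\bmod p$;
\item a class in $H^1(M,\g)$ which vanishes on every cyclic subgroup is zero;
\item either $\g^M=0$, or $M$ has index prime to $p$ in $\rbar(\Gamma_F)$.
\end{enumerate}
\end{ass}

\begin{thm}\label{thm:main}
Suppose that Assumption \ref{ass} holds. Let $S$ be a finite set of places containing those where $\rbar$ ramifies, and for $v\in S$ let $\rho_v:\Gamma_v\to GL_n(W)$ be a normalized lift of $\rbar|_{\Gamma_v}$. Then $\rbar$ has a normalized lift $\rho:\Gamma_F\to GL_n(W)$ such that
\begin{itemize}
\item for $v\in S$, $\rho|_{\Gamma_v}$ is conjugate to $\rho_v$ by a matrix congruent to $1$ mod $p$;
\item $\rho(\Gamma_F)$ contains the kernel of $SL_n(W)\to SL_n(k)$.
\end{itemize}
\end{thm}

Conditions (3) and (4) hold when $M$ is absolutely irreducible. For (4) this is Schur's lemma. For (3) it is the following infinitesimal case of Carayol's theorem \cite{Ca} that traces determine deformations, which is valid for all $p$ and $n$.

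\begin{lem}\label{lem:car}
Let a group $G$ act absolutely irreducibly on $k^n$. A class in $H^1(G,M_n(k))$ which vanishes on every cyclic subgroup is zero.
\end{lem}

\begin{proof}
Let $\eta$ be a cocycle in the class, and write $\gamma$ also for the matrix of $\gamma\in G$. Put $D(\gamma)=\eta(\gamma)\gamma$. Then $D(\gamma\delta)=D(\gamma)\delta+\gamma D(\delta)$. Each $D(\gamma)$ is a commutator $[\gamma,X]$, so it has trace zero. If $\sum a_\gamma\gamma=0$ in $M_n(k)$, it follows that $\tr(\sum a_\gamma D(\gamma)\delta)=0$ for all $\delta\in G$. As $G$ spans $M_n(k)$, we get $\sum a_\gamma D(\gamma)=0$. Thus $D$ extends to a $k$-linear derivation of $M_n(k)$. Every such derivation is inner, so $\eta$ is a coboundary.
\end{proof}

\subsection{Auxiliary primes}
We call $N\in M_n(W)$ \emph{graded} if it is homogeneous of degree one for some $\Z$-grading of $W^n$. Conjugates and scalar multiples of graded matrices are graded. So is any nilpotent matrix which sends the vectors of a basis to distinct basis vectors or to zero.

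For $N$ graded and $t\in1+p\Z_p$, let $t$ act by $t^i$ in degree $i$, and normalize by a scalar in $1+pW$. We obtain $\lambda_N(t)\in SL_n(W)$ such that
\[
\lambda_N(t)N\lambda_N(t)^{-1}=tN,
\]
and $\lambda_N(t)\equiv1\bmod p^r$ whenever $t\equiv1\bmod p^r$.

Let $\X\subset\g$ be the set of nilpotent matrices of rank one; it spans $\g$ over $\F_p$. Each $X\in\X$ lifts to a conjugate $N$ of the matrix unit $E_{12}$, which is graded. Inspection of the centralizer of $E_{12}$ shows that each $Y\in\g$ commuting with $X$ lifts to some $\tilde Y\in\mathfrak{sl}_n(W)$ commuting with $N$.

Now fix $m\geq1$ and a normalized lift $\rho_m:\Gamma_F\to GL_n(W_m)$.

\begin{defn}
A pair $(\sigma,X)\in\Gamma_F\times\g$ is \emph{admissible} if $\omega(\sigma)=1$ and there are a normalized lift $g\in GL_n(W)$ of $\rho_m(\sigma)$ and a graded lift $N$ of $X$ such that $gNg^{-1}=\kappa(\sigma)N$.
\end{defn}

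Given such data, let $q\nmid p$ be a prime at which $\rho_m$ is unramified, with $\rho_m(\sigma_q)=\rho_m(\sigma)$ and $|q|\equiv\kappa(\sigma)\bmod p^{m+1}$. The matrices
\begin{equation}\label{eq:lift}
\rho_q(\sigma_q)=g\,\lambda_N\bigl(|q|/\kappa(\sigma)\bigr),\qquad \rho_q(\tau_q)=\exp(p^mN)
\end{equation}
satisfy the tame relation, so they define a normalized lift of $\rho_m|_{\Gamma_q}$ to $W$. As $p$ is odd, they are congruent to $g$ and $1+p^mX$ modulo $p^{m+1}$.

We recall two formulas for the local pairing. Suppose that $|q|\equiv1\bmod p$ and that $A$ is a finite unramified $\F_p[\Gamma_q]$-module. There is a constant $c_q\in\F_p^\times$ such that
\begin{equation}\label{eq:inv1}
\inv_q(z\cup\eta)=c_q\langle z(\tau_q),\eta(\sigma_q)\rangle
\end{equation}
for $z\in H^1(\Gamma_q,A)$ and unramified $\eta\in H^1(\Gamma_q,A^*)$. If $\Gamma_q$ acts trivially on $A$ and $b:A\times A\to\mu_p$ is alternating, then
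\begin{equation}\label{eq:inv2}
\inv_q b(z\cup z)=2c_q\, b\bigl(z(\tau_q),z(\sigma_q)\bigr).
\end{equation}
If $\tau_q$ acts by $\zeta$ on the $p$th root of a uniformizer, then $c_q$ is a sign independent of $q$.

\subsection{Commuting matrices}
The next lemma is in the spirit of \cite{BS}, but we may test only against nilpotent matrices.

\begin{lem}\label{lem:lin}
Assume that $k\neq\F_3$ if $n=2$. Let $f:\g\to\g$ be an additive map such that $\langle X,f(Y)\rangle=0$ whenever $X\in\X$ and $[X,Y]=0$. Then
\[
f(Y)=cY+[Z,Y]
\]
for unique $c\in k$ and $Z\in\g$. If $f$ is $\Gamma_F$-equivariant as a map $\g\to\g^*$, then $Z\in\z$.
\end{lem}

\begin{proof}
If $cY+[Z,Y]=0$ for all $Y$, then $cZ=0$, and hence $c=0$ and $Z=0$. This gives uniqueness, which implies the last assertion. All maps of the stated form satisfy the hypothesis, so we may subtract them from $f$ freely.

Since $\X$ is stable under $k^\times$, the hypothesis gives $\tr(Xf(Y))=0$. Write $f=\sum f_\theta$, where $\theta$ runs over $\gal(k/\F_p)$ and $f_\theta$ is $\theta$-semilinear. Scaling $Y$ and using independence of characters, we see that each $f_\theta$ satisfies the hypothesis. Now $\tr(Xf_\theta(Y))$ is a linear form on $\g\otimes_k\g^\theta$. It vanishes on the nonzero $SL_n(k)$-submodule spanned by the $X\otimes X$ with $X\in\X$. For $\theta\neq1$, the module $\g\otimes_k\g^\theta$ is irreducible by Steinberg's tensor product and restriction theorems. So $f$ is $k$-linear.

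If $n=2$, identify $\g$ with binary quadratic forms. The tensors $X\otimes X$ then correspond, up to scalars, to fourth powers of linear forms. They span a space of dimension five, since $|\mathbb P^1(k)|\geq5$. The possible $f$ therefore form a space of dimension four, as required.

Let $n\geq3$. Extend $f$ to $M_n(k)$ by $f(1)=0$, and consider its values modulo scalars. For a vector $v$ and a covector $\varphi$, the hypothesis gives
\begin{equation}\label{eq:test}
\varphi(f(Y)v)=0\quad\text{if}\quad \varphi(v)=0,\ \ Yv=\alpha v,\ \ \varphi Y=\alpha\varphi\ \text{ for some }\alpha\in k.
\end{equation}
Consequently, if $P$ is an idempotent of rank one, then $(1-P)f(P)(1-P)$ is a multiple of $1-P$: every vector in $\ker P$ is an eigenvector for it.

For $D$ diagonal and $a\neq b$, the entry $f(D)_{ab}$ vanishes when $D_{aa}=D_{bb}$. So it equals $Z_{ab}(D_{bb}-D_{aa})$ for a constant $Z_{ab}$. After subtracting $[Z,\cdot\,]$, we may assume that $f$ preserves the diagonal matrices. Taking $P=E_{aa}$ gives $f(E_{aa})=c_aE_{aa}$, and $f(1)=0$ shows that the $c_a$ are equal. After another subtraction, $f$ kills the diagonal matrices.

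Let $B$ represent $f(E_{ab})$, chosen so that $B_{dd}=0$ for one index $d\neq a,b$. Taking $P=E_{aa}\pm E_{ab}$ shows that $B$ has image in $ke_a$. Taking $P=E_{bb}+E_{ab}$ then shows that $Be_i=0$ for $i\neq b$. Hence $f(E_{ab})=x_{ab}E_{ab}$ for some $x_{ab}\in k$.

Finally, for distinct $a,b,d$, apply \eqref{eq:test} to
\[
Y=E_{ab}+E_{ad}+E_{bb}+E_{bd},\qquad v=e_b-e_d,\qquad\varphi=e_a^*-e_b^*-e_d^*.
\]
We get $x_{ab}+x_{bd}=x_{ad}$. Thus $x_{ab}=z_a-z_b$ for suitable $z_a$, and $f$ is the commutator with a diagonal matrix.
\end{proof}

\subsection{The classes detected by auxiliary primes}
A lift of $\rbar$ modulo $p^2$ makes $\mathfrak{sl}_n(W_2)$ an extension of $\g$ by $\g$, and $\mathfrak{sl}_n(W_2)\otimes\kappa$ an extension of $\g^*$ by $\g^*$. We write $\beta$ for the connecting maps of both extensions.

\begin{prop}\label{prop:detect}
Suppose that Assumption \ref{ass} holds and that $\rho_m(\Gamma_F)\supset K_m$. Let $\eta\in H^1(\Gamma_F,\g^*)$ satisfy $\langle X,\eta(\sigma)\rangle=0$ for every admissible pair $(\sigma,X)$. If $m=1$, then $\eta=0$. If $m\geq2$, then $\eta\in\beta(\z)$, where $\beta$ is defined by $\rho_m$ mod $p^2$.
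\end{prop}

\begin{proof}
The hypothesis does not depend on the cocycle representing $\eta$, because $\sigma$ fixes $X$. Scaling $X$ shows that in fact $\tr(X\eta(\sigma))=0$.

\smallskip
\noindent\emph{Step 1: reduction to a finite group.}
Let $\Delta$ be the image of $(\rho_m,\kappa\bmod p^{m+1})$. If $\sigma$ has trivial image in $\Delta$, then $(\sigma,X)$ is admissible for all $X\in\X$, with $g=\lambda_N(\kappa(\sigma))$. So $\eta(\sigma)=0$, and $\eta$ is a cocycle on $\Delta$.

Let $M_m$ be the inverse image of $M$ in $SL_n(W_m)$. The coinvariants of $\Gamma_F$ on $\g$ vanish, being dual to $\g^{\Gamma_F}=0$. By the description of the Frattini quotient, $K_m=[\rho_m(\Gamma_F),K_m]$. As $M$ is perfect, $M_m$ lies in the commutator subgroup of $\rho_m(\Gamma_F)$. Thus each element of $M_m$ is $\rho_m(\sigma)$ for some $\sigma$ with $\kappa(\sigma)=1$. We regard $M_m$ as the normal subgroup $M_m\times\{1\}$ of $\Delta$.

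Let $u\in M$ have $p$-power order. Choose a Jordan decomposition $k^n=\bigoplus_a k[y]/(y^{j_a})$ with $u=1+y$. Lift the basis to write $W^n=\bigoplus_aW[y]/(y^{j_a})$, and put $g_u=1+y$. This is the lift used for minimally ramified deformations in \cite[\S2.4.4]{CHT}. The centralizer $C(u)\subset M_n(k)$ has a basis consisting of the maps $E^r_{ab}$ from block $a$ to block $b$ given by
\[
y^s\mapsto y^{s+r},\qquad \max(0,j_b-j_a)\leq r<j_b.
\]
Apart from the projectors $E^0_{aa}$, these lift to graded matrices commuting with $g_u$. If $a\neq b$ and $j_a=j_b$, the same holds for the conjugate of $E^0_{ab}$ by $1+E^0_{ba}$. Therefore the linear form $\ell_u(X)=\tr(X\eta(g_u))$ on $C(u)$ satisfies
\begin{equation}\label{eq:ell}
\ell_u(E^r_{ab})=0\ \text{ if $a\neq b$ or $r>0$},\qquad
\ell_u(E^0_{aa})=\ell_u(E^0_{bb})\ \text{ if }j_a=j_b.
\end{equation}

\smallskip
\noindent\emph{Step 2: the restriction to $K_m$.}
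Suppose that $m\geq2$. The restriction of $\eta$ to $K_m$ factors through an equivariant map $f:\g\to\g^*$. If $X\in\X$ commutes with $Y\in\g$, then $g=\exp(p\tilde Y)$ gives an admissible pair, so $\langle X,f(Y)\rangle=0$. Lemma \ref{lem:lin} applies, since $GL_2(\F_3)$ has no nontrivial perfect subgroup. Thus $f(Y)=cY+[Z,Y]$ with $Z\in\z$.

For a lift $\tilde Z$ of $Z$, the class $\beta(Z)$ is represented by
\[
\sigma\mapsto p^{-1}\bigl(\kappa(\sigma)\rho_m(\sigma)\tilde Z\rho_m(\sigma)^{-1}-\tilde Z\bigr).
\]
It satisfies the hypothesis of the proposition, because $\kappa(\sigma)g^{-1}Ng=N$ for an admissible pair. Its restriction to $K_m$ is $Y\mapsto[Y,Z]$. Replacing $\eta$ by $\eta+\beta(Z)$, we may assume that $Z=0$. We shall show that $\eta$ is then zero.

Suppose that $c\neq0$. Then $\gamma\mapsto(1-pc^{-1}\eta(\gamma))\gamma$ is a homomorphism $M_m\to SL_n(W_2)$ which is trivial on $K_m$. Choose $u\in M$ of order $p$. The image $B$ of $g_u$ satisfies $B^p=1$. Since $B$ is block diagonal mod $p$, each of its diagonal blocks also has $p$th power one.

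Take a block of size $j\geq2$. It has the form $B_0=(1-pY_0)(1+y)$, and \eqref{eq:ell} gives $\tr(Y_0y^r)=0$ in $k$ for $r\geq1$. Its characteristic polynomial is therefore
\[
(x-1)^j\Bigl(1+p\tr\bigl(Y_0(1+y)(x-1-y)^{-1}\bigr)\Bigr)=(x-1)^j+pt(x-1)^{j-1},
\]
where $t=\tr Y_0$. By Nakayama's lemma $B_0$ has a cyclic vector. So $(1+s)^p=1$ in the ring $W_2[s]/(s^j+pts^{j-1})$. If $j\geq3$, this ring maps onto $W_2[s]/(s^2)$, where $(1+s)^p=1+ps\neq1$. If $j=2$, then $ps^2=s^3=0$, and again $(1+s)^p=1+ps\neq1$. This contradiction shows that $c=0$.

\smallskip
\noindent\emph{Step 3: the restriction to $M$.}
We now know that $\eta$ vanishes on $K_m$; this is vacuous for $m=1$. So $\eta|_{M_m}$ is inflated from $M$, and $\ell_u(X)=\tr(X\eta(u))$. We claim that $\ell_u=0$ for each $u\in M$ of $p$-power order.

If $n=2$ and $u\neq1$, then $C(u)$ is spanned by $1$ and $y$. The claim follows from \eqref{eq:ell} and $\tr\eta(u)=0$.

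In general, the quotient of $C(u)$ by its radical is a product of matrix algebras, one for each size $j$ of Jordan block. By \eqref{eq:ell}, $\ell_u$ is a linear combination of their traces. Its value on a primitive idempotent $e\in C(u)$ thus depends only on the rank of $e$, and these values determine $\ell_u$. Choose $w\in M$ with $wuw^{-1}=u^i$ and $i\not\equiv1\bmod p$. Conjugation by $w$ is an automorphism of $C(u)=C(u^i)$, and the cocycle relation gives
\[
\ell_u(e)=\ell_{u^i}(wew^{-1})=i\,\ell_u(wew^{-1})=i\,\ell_u(e).
\]
This proves the claim.

The orthogonal complement of $C(u)$ is $(\mathrm{Ad}\,u-1)\g$. So $\eta$ is a coboundary on each cyclic $p$-subgroup of $M$, hence on each cyclic subgroup. By Assumption \ref{ass}(3) it is a coboundary on $M$.

\smallskip
\noindent\emph{Step 4: conclusion.}
We may now choose the cocycle $\eta$ to vanish on $M_m$. Its values then lie in $\g^M$, so we are done if $\g^M=0$.

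Otherwise, let $\Sigma$ be the group of $(\gamma,t)\in\Delta$ with $\gamma\in K_m$ and $t\equiv1\bmod p$. For such an element and $X\in\X$, choose $\sigma\in\Gamma_F$ with image $(\lambda_N(t),t)\in K_m\cdot(\gamma,t)$. The pair $(\sigma,X)$ is admissible, so $\langle X,\eta(\gamma,t)\rangle=0$. Thus $\eta$ vanishes on $\Sigma M_m$. This subgroup has index prime to $p$ in $\Delta$ by Assumption \ref{ass}(4), so $\eta=0$.
\end{proof}

\subsection{Global classes with prescribed restrictions}
In this subsection $A$ is any finite $\F_p[\Gamma_F]$-module and $\X$ is any subset spanning $A$. Let $L/F$ be a finite Galois extension containing $\mu_p$ such that $\Gamma_L$ acts trivially on $A$, and put $G=\gal(L/F)$. Let $T$ be a nonempty finite set of places, containing those above $p\infty$ and those ramified in $L$. For a family of classes $z_v\in H^1(\Gamma_v,A)$, $v\in T$, put
\[
\Lambda(\eta)=\sum_{v\in T}\inv_v(z_v\cup\eta),\qquad Q(b)=\sum_{v\in T}\inv_v b(z_v\cup z_v).
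\]
Here $\eta\in H^1(G,A^*)$, and $b$ lies in the space $\mathcal B$ of equivariant alternating forms $A\times A\to\mu_p$.

\begin{prop}\label{prop:double}
Suppose that $\Lambda=0$ and $Q=0$. Then there is a class $h\in H^1(\Gamma_F,A)$ such that
\begin{itemize}
\item $h|_{\Gamma_v}=z_v$ for all $v\in T$;
\item each $q\notin T$ at which $h$ ramifies splits completely in $L$, and satisfies $h(\sigma_q)=0$ and $h(\tau_q)\in\X$ for a suitable choice of $\Gamma_q$, $\sigma_q$ and $\tau_q$.
\end{itemize}
\end{prop}

By global reciprocity, both hypotheses are also necessary.

\begin{proof}
\emph{Step 1: a first solution.}
The classes in $H^1(\Gamma_F,A^*)$ unramified outside $T$ form a finite group. By Chebotarev's theorem there is a finite set $T_0$ of primes, split in $L$ and outside $T$, such that any of these classes which is trivial at all primes of $T_0$ is inflated from $G$. Put $T'=T\cup T_0$. Since $\Lambda=0$, the Poitou--Tate sequence gives a class $h_0$, unramified outside $T'$, with $h_0|_{\Gamma_v}=z_v$ for $v\in T$. We shall move its ramification at $T_0$ to better primes.

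\smallskip
\noindent\emph{Step 2: marked primes.}
For $\alpha\in L^\times$ let $\chi_\alpha:\Gamma_L\to\F_p$ be the Kummer character defined by $\zeta$. If it is unramified at a prime $\q$ of $L$, write $[\alpha,\q]$ for its value on Frobenius. For $g\in G$ and $X\in A$ we have
\begin{equation}\label{eq:kummer}
[g\alpha,g\q]=\omega(g)[\alpha,\q],\qquad
\Cor_{L/F}(\chi_\alpha X)|_{\Gamma_L}=\sum_{g\in G}\chi_{g\alpha}\,\omega(g)^{-1}gX.
\end{equation}

Put $U=\prod_{w|T'}L_w^\times/L_w^{\times p}$. A \emph{marked prime of type $t\in U$} is a pair $(\q,\pi)$ as follows. The prime $\q$ of $L$ lies over a prime outside $T'$ which splits completely in $L$. The element $\pi\in L^\times$ is a uniformizer at $\q$, is a unit at all other primes not above $T'$, and has image $t$ in $U$. The \emph{spin} of $(\q,\pi)$ is the function $g\mapsto[g\pi,\q]$ on $G\setminus\{1\}$.

Let $L'/L$ be the finite abelian extension with norm group
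\[
L^\times\prod_{w|T'}L_w^{\times p}\prod_{w\nmid T'}\mathcal O_w^\times.
\]
A prime $\q$ as above has a marking of type $t$ exactly when its Frobenius in $L'$ is the Artin symbol of $t^{-1}$. Note that $h_0|_{\Gamma_L}$ factors through $\gal(L'/L)$.

Suppose we are given finitely many marked primes $(\q_i,\pi_i)$ over distinct primes of $F$, and elements $x_{ig}\in\F_p$. The fields $L((g\pi_i)^{1/p})$ are independent of one another and of $L'$, as one sees from their ramification. Chebotarev's theorem therefore gives the following statement, for every $t$:
\begin{itemize}
\item[$(*)$] over infinitely many primes of $F$ there is a marked prime $(\q,\pi)$ of type $t$ with $[g\pi_i,\q]=x_{ig}$ for all $i$ and $g$.
\end{itemize}

We claim that for each $t$ there are a function $s_t$ and a finite set $E_t$ of primes of $F$ with this property: whenever no $\q_i$ lies over $E_t$, statement $(*)$ holds with the added requirement that $(\q,\pi)$ have spin $s_t$.

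Suppose not. For each of the finitely many possible spins $s$ in turn, we can then choose conditions as in $(*)$ which are met with spin $s$ over only finitely many primes, and which involve no prime of $F$ used before. Imposing all these conditions together contradicts $(*)$. This proves the claim.

\smallskip
\noindent\emph{Step 3: a family of classes.}
Let $X_1,\dots,X_r$ be a list in which each element of $\X$ occurs three times. For each $q\in T_0$ choose a prime $w|q$ of $L$ and a uniformizer $\varpi_w$. Let $\tau_w$ act by $\zeta$ on $\varpi_w^{1/p}$, and write $h_0(\tau_w)=\sum_ia_{wi}X_i$. Let $t_i\in U$ have component $\varpi_w^{-a_{wi}}$ at each chosen $w$, and trivial component elsewhere.

Let $x=(x_{ijg})$ be any family of elements of $\F_p$, indexed by $i<j$ and $g\in G$. By the claim we can choose successively marked primes $(\q_j,\pi_j)$ of type $t_j$ and spin $s_{t_j}$, over distinct primes $q_j\notin\bigcup_iE_{t_i}$, such that $[g\pi_i,\q_j]=x_{ijg}$ for $i<j$. Put
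\[
h_x=h_0+\sum_i\Cor_{L/F}(\chi_{\pi_i}X_i).
\]
By the choice of types, $h_x$ restricts to $z_v$ for $v\in T$ and is unramified outside $T\cup\{q_1,\dots,q_r\}$.

At $\q_j$ choose $\sigma_j,\tau_j$ with $\chi_{\pi_j}(\sigma_j)=0$ and $\chi_{\pi_j}(\tau_j)=1$. Then $h_x(\tau_j)=X_j$, and
\[
h_x(\sigma_j)=h_0(\sigma_j)+\sum_{(i,g)\neq(j,1)}[g\pi_i,\q_j]\,\omega(g)^{-1}gX_i.
\]
The term $h_0(\sigma_j)$ and the terms with $i=j$ depend only on $t_j$. For $i<j$, Hilbert reciprocity shows that $[\pi_j,g\q_i]-[g\pi_i,\q_j]$ depends only on $g$, $t_i$ and $t_j$. By \eqref{eq:kummer}, the same is true of $[g^{-1}\pi_j,\q_i]-\omega(g)^{-1}x_{ijg}$. Therefore
\[
\bigl(h_x(\sigma_j)\bigr)_j=Y+\Phi(x),
\]
where $Y=(Y_j)\in A^r$ is independent of $x$ and $\Phi$ is linear. Explicitly, $\Phi$ sends the basis vector indexed by $(i,j,g)$ to the vector with $g^{-1}X_j$ in position $i$, with $\omega(g)^{-1}gX_i$ in position $j$, and zero elsewhere. It remains to show that $Y$ is in the image of $\Phi$.

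\smallskip
\noindent\emph{Step 4: the cokernel of $\Phi$.}
Let $(\phi_j)\in\Hom(A,\F_p)^r$ annihilate the image. Then
\begin{equation}\label{eq:ann}
\phi_j(gX_i)+\omega(g)\phi_i(g^{-1}X_j)=0
\end{equation}
for all $g$ and all $i<j$. Replacing $g$ by $g^{-1}$ shows that this holds for all $i\neq j$.

Take $g=1$. Since each element of $\X$ occurs three times, $\phi_j$ depends only on $X_j$. Writing it as $\phi_{X_j}$, we have $\phi_X(X')=-\phi_{X'}(X)$ for all $X,X'\in\X$. As $\X$ spans $A$ and $p$ is odd, there is an alternating form $b$ with $\phi_j=b(X_j,\cdot\,)$. Equation \eqref{eq:ann} for general $g$ says that $b\in\mathcal B$.

Apply global reciprocity to $b(h_x\cup h_x)$, with all $x_{ijg}$ equal to zero. The places of $T$ contribute $Q(b)=0$, and the other places where $h_x$ is unramified contribute zero. By \eqref{eq:inv2},
\[
\sum_j\phi_j(Y_j)=\sum_jb(X_j,Y_j)=0.
\]
So $Y$ lies in the image of $\Phi$, and we take $h=h_x$ with $\Phi(x)=-Y$.
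\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We return to $A=\g$, with $\X$ the nilpotent matrices of rank one. At a finite place where a normalized lift modulo $p^m$ is unramified, it has an unramified normalized lift to $W$. At an archimedean place it lifts because $p$ is odd. We use such lifts whenever we enlarge a set of places without further comment.

For each $Y\in\g$, add to $S$ a prime $q$ which splits in the field cut out by $\rbar$, with an unramified normalized lift satisfying $\rho_q(\sigma_q)\equiv1+pY\bmod p^2$. The image of any lift modulo $p^m$ with these local components then contains $K_m$.

Suppose that we have a normalized lift $\rho_m$ modulo $p^m$, unramified outside a finite set $T\supset S$, together with normalized lifts $\rho_v$ of $\rho_m|_{\Gamma_v}$ to $W$ for all $v\in T$. We shall construct the same data for $m+1$, with $\rho_{m+1}$ lifting $\rho_m$, and with each old $\rho_v$ changed only by conjugation by a matrix congruent to $1$ mod $p^m$. The theorem follows on passing to the limit.

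\smallskip
\noindent\emph{Step 1: a provisional lift.}
Let $\eta\in H^1(\Gamma_F,\g^*)$ be everywhere locally trivial. By Chebotarev's theorem $\eta(\sigma)\in(\sigma-1)\g^*$ for all $\sigma$. So $\eta=0$, by Proposition \ref{prop:detect} applied to $\rho_1=\rbar$. By duality, an everywhere locally trivial class in $H^2(\Gamma_F,\g)$ is zero. Hence $\rho_m$ has a normalized lift $\rho'$ modulo $p^{m+1}$.

Let $L$ be the field cut out by $\rho'$ and $\mu_{p^{m+1}}$. Enlarge $T$ to contain the places above $p\infty$ and those ramified in $L$. For $v\in T$ define a cocycle $z_v$ by
\[
\rho_v\equiv(1+p^mz_v)\rho'|_{\Gamma_v}\mod p^{m+1}.
\]
We shall enlarge $T$, choosing $\rho_q$ at the new primes, until $\Lambda$ and $Q$ vanish.

\smallskip
\noindent\emph{Step 2: a relation that holds for all choices.}
For $Z\in\z$ define $b_Z\in\mathcal B$ by $b_Z(X,Y)=\langle[X,Y],Z\rangle$. Put $\epsilon=1/2$ if $m=1$, and $\epsilon=0$ otherwise. With $\beta$ defined by $\rho'$ mod $p^2$, we claim that
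\begin{equation}\label{eq:auto}
\Lambda(\beta(Z))+\epsilon\,Q(b_Z)=0.
\end{equation}

Write $o(\cdot)$ for the obstruction to lifting from $W_{m+1}$ to $W_{m+2}$. Let $r$ be a set-theoretic lift of $\rho'$, let $\tilde z_v$ be a lift of $z_v$ to $\mathfrak{sl}_n(W_2)$, and put $e(x)=1+x+x^2/2$. For matrices $a,a'$ divisible by $p^m$ we have
\[
e(a)e(a')\equiv e(a+a')+\tfrac12[a,a']\mod p^{m+2}.
\]
Computing with the set-theoretic lift $e(p^m\tilde z_v)r$, we find that
\[
o\bigl((1+p^mz_v)\rho'|_{\Gamma_v}\bigr)=o(\rho')|_{\Gamma_v}+\beta(z_v)+\epsilon\,[z_v\cup z_v].
\]
The left side is zero, because $\rho_v$ is defined over $W$. Pair with $Z$ and sum the invariants over $T$. The class $o(\rho')$ contributes zero by global reciprocity. Moreover, $\beta(z_v)\cup Z-z_v\cup\beta(Z)$ is the image of $z_v\cup Z$ under the connecting map of $1\to\mu_p\to\mu_{p^2}\to\mu_p\to1$. This map is zero on $H^1$ by Kummer theory. This proves \eqref{eq:auto}.

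\smallskip
\noindent\emph{Step 3: primes which vary $Q$.}
For each $X\in\X$, add to $T$ a prime $q$ split in $L$. Give it the lift \eqref{eq:lift} with $\sigma=1$ and $g=\exp(p^m\tilde Y)$, where $Y\in\g$ commutes with $X$. Then $z_q(\tau_q)=X$ and $z_q(\sigma_q)=Y$. We leave $Y$ free.

If $m\geq2$, add a second prime $q$ for each $X\in\X$. Take $g=1+p^{m-1}N$. By Step 1 of the proof of Proposition \ref{prop:detect}, there is a $\sigma$ with $\rho_m(\sigma)=g$ and $\kappa(\sigma)=1$. Choose $q$ with Frobenius $\sigma$ in $\gal(L/F)$. Give it the conjugate of the lift \eqref{eq:lift} by $1+p\tilde B$, where $\tilde B$ lifts some $B\in\g$. The conjugation does not change $\rho_q$ mod $p^m$, nor $z_q(\tau_q)=X$. It adds $[B,X]$ to $z_q(\sigma_q)$. We leave $B$ free.

Varying these parameters changes the $z_q$ by unramified classes, so it does not change $\Lambda$. By \eqref{eq:inv2}, it changes $Q$ by an arbitrary element of the span of the linear forms
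\[
b\mapsto b(X,Y)\quad([X,Y]=0),\qquad\text{and, if $m\geq2$,}\qquad b\mapsto b(X,[B,X]).
\]

Let $\mathcal B_0\subset\mathcal B$ be the common kernel of these forms. Write $b\in\mathcal B_0$ as $b(X,Y)=\langle X,f(Y)\rangle$ and apply Lemma \ref{lem:lin}. The form $\langle X,cY\rangle$ is symmetric and the form $\langle X,[Z,Y]\rangle$ is alternating. So $c=0$, and $b=b_Z$ for some $Z\in\z$.

If $m\geq2$, then $\mathcal B_0=0$. Indeed $[X,[B,X]]=2\tr(BX)X$ for $X\in\X$, and these elements span $\g$.

\smallskip
\noindent\emph{Step 4: making $\Lambda$ and $Q$ vanish.}
Consider the linear forms $\eta\mapsto\langle X,\eta(\sigma)\rangle$ on $H^1(\gal(L/F),\g^*)$, for admissible pairs $(\sigma,X)$. By Proposition \ref{prop:detect}, their common kernel is zero if $m=1$ and is contained in $\beta(\z)$ if $m\geq2$. By \eqref{eq:auto}, $\Lambda$ vanishes on this kernel. So $-\Lambda$ is a linear combination of the forms.

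For each term of the combination, add to $T$ a prime with Frobenius $\sigma$ in $\gal(L/F)$, with the lift \eqref{eq:lift} for a suitable multiple of $X$. By \eqref{eq:inv1} we obtain $\Lambda=0$.

Now $Q$ vanishes on $\mathcal B_0$. This is trivial for $m\geq2$, and for $m=1$ it follows from \eqref{eq:auto} applied to the enlarged set $T$. We can therefore choose the parameters of Step 3 so that $Q=0$.

\smallskip
\noindent\emph{Step 5: the lift.}
Let $h$ be a cocycle in the class given by Proposition \ref{prop:double}, and put $\rho_{m+1}=(1+p^mh)\rho'$. At $v\in T$ it agrees with $\rho_v$ mod $p^{m+1}$, after conjugating $\rho_v$ by a matrix congruent to $1$ mod $p^m$. At a prime $q\notin T$ where it ramifies, we have
\[
|q|\equiv1\bmod p^{m+1},\qquad\rho_{m+1}(\sigma_q)=1,\qquad\rho_{m+1}(\tau_q)=1+p^mX
\]
with $X\in\X$. So \eqref{eq:lift}, with $\sigma=1$ and $g=1$, lifts $\rho_{m+1}|_{\Gamma_q}$ to $W$. Adding these primes to $T$ completes the induction. \qed

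\section{Semisimple representations}\label{sec:app}

We use two local results. Let $F_v$ be a local field and $\rbar_v:\Gamma_v\to GL_n(k)$ any representation.
\begin{itemize}
\item $\rbar_v$ lifts to $GL_n(W_2)$. This is due to B\"ockle \cite{Bo}.
\item $\rbar_v$ lifts to $GL_n(W)$. This is a theorem of Luo, which we use as it is stated in \cite[\S1.1]{Lu}; it is Theorem 1.1 of reference [17] there.
\end{itemize}
Both are elementary at archimedean places. By the second result and Theorem \ref{thm:main}, if $p$ is odd and $p\nmid n$, every absolutely irreducible $\rbar$ satisfying Assumption \ref{ass} lifts to $W$.

In proving Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} we may assume that $\rbar$ is absolutely irreducible. Indeed, an irreducible representation is absolutely irreducible over its field of endomorphisms $k_1$, and a lift over $W(k_1)$ gives one over $W(k)$ by restriction of scalars. We may also assume that $n>1$. We write $V$ for the space of $\rbar$ and $\Gamma$ for its image.

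\subsection{Proof of Theorem \ref{thm:C}}\label{sec:p2}
The obstruction lies in $H^2(\Gamma_F,M_n(k))$. Restriction to $F(\mu_p)$ is injective on this group and preserves semisimplicity. So we may assume first that $\mu_p\subset F$, and then again that $\rbar$ is absolutely irreducible. The module $M_n(k)$ is now its own Tate dual.

By Chebotarev's theorem and Lemma \ref{lem:car}, an everywhere locally trivial class in $H^1(\Gamma_F,M_n(k))$ is zero. By duality the same holds in $H^2$. The obstruction is everywhere locally trivial by \cite{Bo}, so it vanishes. \qed

\subsection{Elements of $p$-power order in simple groups}

\begin{lem}\label{lem:simple}
Let $p\geq5$. Let $\mathsf S$ be a nonabelian finite simple group with a nontrivial projective representation over $\bar\F_p$ of dimension less than $(p-1)(p-2)$. Then there is an integer $i\not\equiv0,1\bmod p$ such that every $u\in\mathsf S$ of $p$-power order is conjugate to $u^i$. If $\mathsf S$ is of Lie type in characteristic $p$, we may take $i=4$.
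\end{lem}

\begin{proof}
We may assume that $p$ divides $|\mathsf S|$. If a Sylow $p$-subgroup has order $p$, then its normalizer does not centralize it, by Burnside's transfer theorem. This gives $i$. For the remaining cases we use the classification.

In an alternating group, $u^2=wuw^{-1}$ for some permutation $w$, and the even permutation $w^2$ conjugates $u$ to $u^4$. Suppose that $\mathsf S$ is sporadic or the Tits group, with $p^2$ dividing its order. The tables in \cite{Atlas} show that all character values at $u$ lie in the quadratic subfield of $\Q(\mu_p)$, so again $i=4$ works.

The same statement on character values holds for unipotent elements in groups of Lie type in good odd characteristic $p$, by \cite[Theorem 1.8]{TZ}. The only bad case with $p\geq5$ is $E_8$ in characteristic $5$, which has no nontrivial projective representation of dimension less than $248$.

Finally, let $\mathsf S$ be of Lie type over $\F_q$, with $p\nmid q$, and let $\mathbf G$ be the corresponding simply connected group. Lift $u$ to a semisimple element of the finite group of rational points. Centralizers of semisimple elements of $\mathbf G$ are connected, so by the Lang--Steinberg theorem conjugacy may be tested in $\mathbf G$. If $-1$ lies in the Weyl group, take $i=-1$.

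Otherwise $\mathbf G$ has type $A_l$ with $l\geq2$, $D_l$ with $l$ odd, or $E_6$. Put $\varepsilon=1$ in the split case and $\varepsilon=-1$ in the twisted case. Frobenius acts on a maximal torus by $t\mapsto t^{\varepsilon q}$, up to the Weyl group. So $u$ is conjugate to $u^{\varepsilon q}$, and we are done unless $q\equiv\varepsilon\bmod p$.

In that case $q\geq p-1$, and $q\geq p+1$ if $\varepsilon=1$. The group $\mathsf S$ contains a central extension of $PSL_3(q)$ if $\varepsilon=1$, and of $PSU_3(q)$ if $\varepsilon=-1$. By the Landazuri--Seitz bounds \cite{LS}, a nontrivial projective representation of these groups in characteristic $p$ has dimension at least $q(q-1)\geq(p-1)(p-2)$. This contradicts the hypothesis.
\end{proof}

The conclusion of the lemma passes to direct products of groups with the same $i$. It also passes to central extensions by groups of order prime to $p$, since an element of $p$-power order then has a unique lift of $p$-power order.

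\subsection{Proof of Theorem \ref{thm:A}}\label{sec:small}
Here $1<n<p$, so $p$ is odd. We use three results on finite groups.
\begin{enumerate}
\item[(a)] For $p$ odd, an irreducible Brauer character of a $p$-solvable group has a unique $p$-rational irreducible lift \cite{Is}.
\item[(b)] Let $H$ be a finite group generated by its elements of $p$-power order, with a faithful irreducible representation over $\bar\F_p$ of dimension $d$, where $1<d<p$. Then either its Sylow $p$-subgroups have order $p$, or $H/Z(H)$ is a product of simple groups of Lie type in characteristic $p$ (\cite{BZ}, \cite[Theorem 2.1]{GHT}).
\item[(c)] For a quasisimple group of Lie type in characteristic $p\geq5$, other than $SL_2(p)$ and $PSL_2(p)$, every module over $\bar\F_p$ of dimension less than $p$ is semisimple (\cite{Ja}; see also \cite{Gu}).
\end{enumerate}

We argue by induction on $n$, for all $F$. If $V$ is induced over $k$ from a proper open subgroup, we lift the inducing representation and induce the lift. So assume that it is not.

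Suppose that $\Gamma$ is $p$-solvable. By uniqueness, the character given by (a) is fixed by every automorphism fixing the Brauer character of $V$. It therefore takes values in $W$. Since $\rbar$ is absolutely irreducible, the corresponding lift can be realized over $W$ by \cite[Th\'eor\`eme 2]{Ca}.

Suppose now that $\Gamma$ is not $p$-solvable. Let $M$ be the subgroup generated by its elements of $p$-power order. We verify Assumption \ref{ass}; condition (4) is clear. By Clifford's theorem $V|_M$ is isotypic over $k$. The irreducible constituents $V_a$ of $V|_M\otimes\bar k$ are thus Galois conjugate and faithful, and (b) applies to $M$.

Suppose that a Sylow $p$-subgroup has order $p$. As $M$ has no normal $p$-complement, it is perfect, and (2) follows from Burnside's theorem. Condition (3) holds because the Sylow subgroup is cyclic.

Otherwise $M$ is a central product of quasisimple groups $M_l$ of Lie type in characteristic $p$. So (1) holds. Either $n=2$, or $p\geq5$ and (2) follows from Lemma \ref{lem:simple}. It suffices to prove (3) for each of the modules $\Hom(V_a,V_b)$. If $V_a\cong V_b$, this is Lemma \ref{lem:car}, applied over a finite extension of $k$.

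If $V_a\not\cong V_b$, then $n\geq4$ and $p\geq5$. For some $l$, the restrictions of $V_a$ and $V_b$ to $M_l$ are multiples of two non-isomorphic Galois conjugate simple modules. The group $M_l$ is not $SL_2(p)$ or $PSL_2(p)$, whose simple modules are defined over $\F_p$. The dimensions of the two modules add up to at most $n<p$. By (c), both $H^0$ and $H^1$ of $M_l$ with coefficients in $\Hom(V_a,V_b)$ vanish. Hence $H^1(M,\Hom(V_a,V_b))=0$ by inflation and restriction. \qed

\subsection{Proof of Theorem \ref{thm:B}}\label{sec:large}
We argue by induction on $n$, enlarging $k$ whenever convenient. The hypotheses pass to divisors of $n$. As before, we may therefore assume that $V\otimes\bar k$ is not induced. Let $Z$ be the centre of $\Gamma$, and let $H/Z$ be a minimal normal subgroup of $\Gamma/Z$. Then $V|_H$ is isotypic, with constituents of dimension greater than one.

If $V|_H$ is reducible over $\bar k$, Clifford theory writes $V\otimes\bar k$ as a tensor product of two irreducible projective representations of smaller dimension. By Tate's theorem that $H^2(\Gamma_F,\Q/\Z)=0$ \cite[\S6]{Se}, the first factor may be taken to be a linear representation, and then so is the second. We lift both factors and take their tensor product.

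So let $H$ act absolutely irreducibly. If $p\nmid|H|$, then $H^2(\Gamma,\g)=H^2(\Gamma/H,\g^H)=0$, and the inclusion $\Gamma\subset GL_n(k)$ itself lifts to $W$.

Suppose that $p$ divides $|H|$. The group $H/Z$ is not a $p$-group, since $H$ fixes no line. So it is a power of a nonabelian simple group of order divisible by $p$, to which Lemma \ref{lem:simple} applies. The group $M=[H,H]$ is perfect and absolutely irreducible, and it satisfies Assumption \ref{ass} by Lemmas \ref{lem:simple} and \ref{lem:car}. \qed

\begin{rem}
The bound on the dimension in Lemma \ref{lem:simple} was used only for $E_8$ in characteristic $5$, and for types $A_l$ ($l\geq2$), $D_l$ ($l$ odd) and $E_6$ with $q\equiv\varepsilon\bmod p$. So let $p\geq5$ and let $n$ be any integer prime to $p$. Suppose that $\Gamma$ has an absolutely irreducible quasisimple normal subgroup outside these families. Then $\rbar$ lifts to $GL_n(W(k))$, with no extension of $k$.
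\end{rem}

Our construction adds primes at every step, which leaves the following open.

\begin{ques}
Can the lifts in Theorems \ref{thm:A} and \ref{thm:B} always be chosen to ramify at only finitely many primes?
\end{ques}

\end{document}
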